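\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Fact}{Fact}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\ma}{\mathfrak m}
\newcommand{\e}{\varepsilon}

\title[Universality of the complex mobility]{Universality of the complex mobility of the planar random barrier model at extreme disorder}
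\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the random walk with conductances $e^{-\beta E}$ defined by independent energy barriers. Its complex mobility, suitably rescaled, is predicted to converge as $\beta\to\infty$ to a master curve which does not depend on the barrier distribution. We prove this prediction, known as ac universality, for barriers on the sites of the triangular lattice. The convergence is uniform down to zero frequency. The crossover frequency is $e^{-\beta E_c}\beta^{-91/36+o(1)}$, where $E_c$ is the percolation threshold, and the master curve grows like $w(\log w)^{-91/36}$. For barriers on the edges of $\Z^2$ we prove that the rescaled mobility is asymptotically independent of the barrier distribution.
\end{abstract}

\maketitle

\section{Introduction}

The complex mobility $\sigma(\omega)$, or ac conductivity, measures the current produced in a medium by a weak field of frequency $\omega$. In disordered solids it is constant up to a crossover frequency and then grows a little more slowly than $\omega$. Once both axes are rescaled, data from different temperatures and materials fall close to one master curve (cf.~\cite{DMRS,DS1}). The basic model for this phenomenon is the \emph{random barrier model}, a random walk with conductances $e^{-\beta E}$, where the barriers $E$ are independent and $\beta$ is the inverse temperature. \emph{Ac universality}, as formulated by Dyre and Schr{\o}der \cite{DS1,DS2}, concerns the extreme disorder limit $\beta\to\infty$. It states that $\sigma(\omega)/\sigma(0)$ becomes a function of a single rescaled frequency, and that this function is the same for all barrier distributions with a positive density at the percolation threshold.

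The evidence for this law comes from simulations and from approximations of effective medium type (cf.~\cite{DS1,LFLM,SD}). On the rigorous side, the complex mobility of a walk on a torus was characterized in \cite{FSi}. Motivated by the expected universal laws, Faggionato and Salvi \cite{FSa} proved that it has a deterministic infinite-volume limit for a fixed law of the conductances. To our knowledge, ac universality has not been proved for any model in dimension larger than one.

In this work we prove it for barriers on the sites of the triangular lattice. We also identify the crossover frequency and the high-frequency behavior of the master curve (Theorem~\ref{main}). For barriers on the edges of $\Z^2$ we prove independence of the barrier distribution (Theorem~\ref{square}), but not convergence.

We add some comments on the derivation. The underlying picture is that of critical path analysis \cite{AHL}. Barriers far below the threshold, on the scale $1/\beta$, act as short circuits, and barriers far above it as open circuits. What remains is a network whose capacitors are near-critical percolation clusters and whose resistors are pivotal barriers. In the limit the conductances are unbounded in both directions and the volume of the clusters per unit area diverges, so the usual homogenization estimates are not uniform in $\beta$. We therefore first prove that the infinite-volume limit is uniform in $\beta$, also at zero frequency. We then show, by a maximum principle applied to the extreme edge carrying a current, that only edges with four long arms matter. This leaves a finite network, whose convergence we prove.

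The last step rests on the scaling limits constructed by Garban, Pete and Schramm \cite{GPS13,GPS18} and on the convergence of near-critical clusters proved by Yao \cite{Y24} with the method of \cite{CCK}. Networks of clusters joined at marked pivotal points were proposed in \cite{CFN} and used for the minimal spanning tree in \cite{MST}. Our arm estimates adapt those of \cite{DSV,GPS18,Ke}. The walk with unit conductances on a critical cluster, treated in \cite{DMMY}, is a different problem: here the resistance inside the clusters is negligible.

\medskip
{\bf Outline of the paper}. Section~\ref{s:model} contains the model and the results, and Section~\ref{s:prel} the percolation tools. In Section~\ref{s:loc} we pass to finite volume and treat zero frequency. In Section~\ref{s:red} we reduce to a network of clusters, and in Section~\ref{s:lim} we prove that it converges. Section~\ref{s:end} concludes the proofs. The arm estimates are proved in Appendix~\ref{app}.

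\section{Model and main results}\label{s:model}

We consider two models with vertex set $\Z^2$ and edges $\{x,x+z\}$, $z\in\cN_*$.
\begin{itemize}
\item \emph{Triangular model}: $\cN_*=\{e_1,e_2,e_1-e_2\}$. The sites carry i.i.d.\ barriers $E_x$, and $E_{x,y}:=\max\{E_x,E_y\}$.
\item \emph{Square model}: $\cN_*=\{e_1,e_2\}$. The edges carry i.i.d.\ barriers $E_{x,y}$.
\end{itemize}
We call \emph{elements} the sites in the first case and the edges in the second. In both cases the percolation threshold is $1/2$. The distribution function $F$ of the barriers is \emph{admissible} if it is supported on $[0,\infty)$ and there is $E_c$ with $F(E_c)=1/2$ at which $F$ has a finite positive derivative.

The walk has conductances $c_{x,y}=e^{-\beta E_{x,y}}$. By symmetry its mobility matrix is scalar in the usual embedding of the lattice, so we only consider the entry $(1,1)$. Let $\cN=\cN_*\cup(-\cN_*)$ and $\gamma=\sum_{z\in\cN}c_{0,z}z_1$, and let $\mathbb L$ be the generator of the environment viewed from the particle.

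\begin{Fact}[{\cite[Theorem 2.7]{FSa}}]
For $\omega>0$, the complex mobility of the periodized walk converges almost surely, as the period diverges, to
\begin{equation}\label{sigma}
\sigma_\beta(\omega)=\sum_{z\in\cN}\E[c_{0,z}]z_1^2-2\langle\gamma,(i\omega-\mathbb L)^{-1}\gamma\rangle_{L^2(\Pp)}.
\end{equation}
\end{Fact}

The dc mobility is $\sigma_\beta(0):=\lim_{\omega\downarrow0}\sigma_\beta(\omega)$. Let $\pi_1(n)$ and $\pi_4(n)$ be the critical probabilities of one arm and of four alternating arms from the origin to distance $n$, defined as in \cite{GPS13}. We set
\[
n:=\min\Big\{n'\ge1:\ n'^2\pi_4(n')\ge\frac{\beta}{F'(E_c)}\Big\},\qquad
\omega_\beta:=\frac{e^{-\beta E_c}}{n^2\pi_1(n)} .
\]
On the triangular lattice $\pi_1(n)=n^{-5/48+o(1)}$ and $\pi_4(n)=n^{-5/4+o(1)}$ \cite{LSW,SW}. Hence $\omega_\beta=e^{-\beta E_c}\beta^{-91/36+o(1)}$.

\begin{Theorem}\label{main}
Consider the triangular model. There is a continuous function $\Sigma:[0,\infty)\to\mathbb C$ with $\Sigma(0)\in(0,\infty)$ such that, for every admissible $F$,
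\[
\lim_{\beta\to\infty}e^{\beta E_c}\sigma_\beta(\omega_\beta w)=\Sigma(w),\qquad\text{hence}\qquad
\lim_{\beta\to\infty}\frac{\sigma_\beta(\omega_\beta w)}{\sigma_\beta(0)}=\frac{\Sigma(w)}{\Sigma(0)},
\]
uniformly for $w$ in compact subsets of $[0,\infty)$. Moreover, for some $c,C>0$,
\begin{equation}\label{high}
\frac{c\,w}{(\log w)^{91/36}}\le|\Sigma(w)|\le\frac{C\,w}{(\log w)^{91/36}}\qquad\forall w\ge2 .
\end{equation}
\end{Theorem}

\begin{Theorem}\label{square}
Consider the square model, and set $\Sigma^F_\beta(w):=e^{\beta E_c}\sigma_\beta(\omega_\beta w)$ for admissible $F$. Every sequence $\beta\to\infty$ has a subsequence along which $\Sigma_\beta^F$ converges locally uniformly on $[0,\infty)$. Every limit is unbounded and is positive at $0$. If $\tilde F$ is admissible and $\tilde\beta/\tilde F'(\tilde E_c)=\beta/F'(E_c)$, then $\Sigma^F_\beta-\Sigma^{\tilde F}_{\tilde\beta}\to0$ locally uniformly on $[0,\infty)$.
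\end{Theorem}

\begin{Remark}
The effective medium approximation predicts $w/\log w$ in place of \eqref{high} (cf.~\cite{DS1}). The number $91/36=8/3-5/36$ is the percolation exponent of the mean square cluster radius (cf.~\cite{GAA}). We obtain no closed formula for $\Sigma$, and we prove nothing in dimension three.
\end{Remark}

\section{Preliminary results}\label{s:prel}

Until the end of Section~\ref{s:red} we treat both models. The constants $c,C$ may depend on $F$ but not on $\beta$, which is taken large.

\subsection{Rescaling}
Set $\eta:=1/n$, $b:=n^2\pi_4(n)$ and $m:=1/(n^2\pi_1(n))$. By minimality of $n$ we have $b\sim\beta/F'(E_c)$. We write $\eta\to0$ for $\beta\to\infty$.

Write the barrier of an element $z$ as $F^{-1}(U_z)$ with $U_z$ uniform on $[0,1]$, and give $z$ the \emph{label} $\lambda_z:=b(U_z-\frac12)$. In the triangular model the label of an edge is the larger label of its endpoints. From now on $c_e$ denotes the rescaled conductance $e^{-\beta(E_e-E_c)}$. Then $c_e=h(\lambda_e)$, where $h$ is non-increasing and is bounded for fixed $\beta$. Since $F^{-1}$ is monotone and has derivative $1/F'(E_c)$ at $\frac12$, there is $\alpha=\alpha(F)>0$ such that
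\begin{equation}\label{h}
\begin{gathered}
h(\lambda)\to e^{-\lambda}\ \text{ locally uniformly as }\eta\to0,\\
h(\lambda)\le e^{-\alpha\lambda}\ \text{ for }\lambda\ge0,\qquad h(\lambda)\ge e^{\alpha|\lambda|}\ \text{ for }\lambda\le0 .
\end{gathered}
\end{equation}
For $s\ge0$ define, with $\tau_z$ the shifts of the environment,
\[
\Psi(s):=\inf_{\theta\in L^2(\Pp)}\Big\{\sum_{z\in\cN_*}\E\big[c_{0,z}(z_1+\theta\circ\tau_z-\theta)^2\big]+sm\,\E[\theta^2]\Big\}.
\]
Expanding the square and using the spectral theorem, we get from \eqref{sigma} that
\begin{equation}\label{spec}
\Psi(s)=\Psi(0)+\int_{(0,\infty)}\frac{s}{s+t}\,\varrho(dt),\qquad e^{\beta E_c}\sigma_\beta(\omega_\beta w)=2\Psi(iw),
\end{equation}
for a finite positive measure $\varrho$. The first formula extends $\Psi$ to $\mathbb C\setminus(-\infty,0)$.

We place the model on $\eta\Z^2$ and use the sup norm. A \emph{box} is a half-open square $B$ with integer corners, $|B|$ is its area, and $\square$ denotes a box of side one. The \emph{mass} of a set $D$ of sites is $\ma(D):=m\,\#D$. For finite $D$ we set
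\[
\cE_D(u):=\sum_{e\subset D}c_e(\nabla_eu)^2,\qquad Q_D(u):=\cE_D(u)+sm\sum_{x\in D}(u(x)-x_1)^2,
\]
and $N(D):=\min_uQ_D(u)$.

\begin{Lemma}\label{var}
We have $\E N(B)\le|B|\Psi(s)$. If $U$ is a random function on $\eta\Z^2$ with $\sup_x\E(U(x)-x_1)^2<\infty$, then $\Psi(s)\le\liminf_{|B|\to\infty}\E Q_B(U)/|B|$.
\end{Lemma}
\begin{proof}
For the first claim use $u(x)=x_1+\eta\,\theta\circ\tau_{x/\eta}$. For the second, let $\theta$ be the average over $x\in B$ of $\eta^{-1}(U(x)-x_1)\circ\tau_{-x/\eta}$ and apply Jensen's inequality. The boundary terms vanish as $|B|\to\infty$, since $h$ is bounded.
\end{proof}

\subsection{Arm estimates}
A \emph{$k$-path} is a path whose edges have labels at most $k$. This defines $k$-connected sets and $k$-clusters, singletons included. Level $k=0$ is critical percolation. Let $\pi_1(r,R)$ and $\pi_4(r,R)$ be the critical arm probabilities for an annulus of radii $r,R$ in $\eta\Z^2$.

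We use the following standard facts (cf.~\cite{Ke,No}). Arm probabilities are quasi-multiplicative. For fixed $k$, the RSW bounds hold on bounded scales and arm probabilities are comparable to the critical ones. For fixed $k<0$, the largest diameter of a $k$-cluster meeting $\square$ has an exponential tail, uniformly in $\eta$. As $\eta\to0$ and then $k\to\infty$, a given rectangle is crossed by a $k$-path with probability tending to one, and the largest diameter of a $(-k)$-cluster meeting $\square$ tends to zero in probability. Finally, for some $a\in(0,1)$,
\begin{equation}\label{arms}
\pi_1(r,R)\le C(r/R)^a,\qquad\pi_1(r,R)\,\pi_4(r,R)\ge c(r/R)^{2-a}.
\end{equation}
On the square lattice the second bound follows from Beffara's inequality in the appendix of \cite{GPS10} and the five-arm exponent $2$. Summing over dyadic scales gives, for $\eta\le R\le1$,
\begin{equation}\label{sum}
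b^{-1}\sum_{|z|\le R}\pi_4(\eta,|z|\vee\eta)\le\frac{CR^2}{\pi_4(R,1)}\le CR^a .
\end{equation}

Given $k\ge1$, an element or an edge is \emph{black} if its label is at most $-k$, \emph{white} if its label exceeds $k$, and \emph{gray} otherwise. Let $\cW_k(x;r,R)$ be the following event in the annulus of radii $r,R$ around $x$: there is a set $S$ of sites such that no black edge of the annulus leaves $S$, and both $S$ and its complement contain a $k$-path crossing the annulus. This event passes to sub-annuli. By convention, annulus events are sure if $R\le8r$.

\begin{Proposition}\label{window}
There is $c_0>0$ such that, if $k\ge1$, $\eta\le r\le R\le1$ and $kR^a\le c_0$, then:
\begin{itemize}
\item[(i)] $\cW_k(x;r,R)$ has probability at most $C\pi_4(r,R)$, and a $k$-path crosses the annulus with probability at most $C\pi_1(r,R)$;
\item[(ii)] the probability that $x$ has a $k$-path to distance $2R$ but no $(-k)$-path to distance $R$ is at most $CkR^a\pi_1(n)$.
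\end{itemize}
\end{Proposition}
The proof is given in Appendix~\ref{app}.

\subsection{Important edges and fragile sites}
Fix $A\ge1$ with $e^{-\alpha A}\le4^{-5}$, and set $k_j:=Aj$ and $\rho_j:=4^{-j}$. A set of sites is \emph{$j$-large} if its diameter is at least $\rho_j$. If $\rho_j\le\eta$, every set is declared $j$-large.

\begin{Definition}
For $j\ge1$ we define the following sets.
\begin{itemize}
\item $\cI_j$ is the set of edges $e=\{x,y\}$ with $|\lambda_e|\le k_j$ for which there is a union $S$ of $(-k_j)$-clusters such that $x$ lies in a $j$-large $k_j$-connected subset of $S$, and $y$ in such a subset of $S^c$.
\item $\cV_j$ is the set of sites whose $k_j$-cluster is $j$-large.
\item $\cF_j$ is the set of sites whose $k_{j+1}$-cluster is $(j-1)$-large and whose $(-k_j)$-cluster is not $j$-large (\emph{fragile} sites). We set $\cF_{\ge j}:=\bigcup_{i\ge j}\cF_i$.
\item $\cR_j$ is the set of sites whose $(-k_i)$-cluster is $i$-large for all $i\ge j$.
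\end{itemize}
\end{Definition}
Applying the definition of $\cF_j$ successively for $j=K,K+1,\dots$ gives
\begin{equation}\label{robust}
\cV_{K-1}\subset\cR_K\cup\cF_{\ge K}.
\end{equation}
Below, $\cI_j\cap B$ is the set of edges of $\cI_j$ with an endpoint in $B$.

\begin{Lemma}\label{moments}
There is $p>1$ such that, for all $j\ge1$,
\[
\|\#(\cI_j\cap\square)\|_2\le Cj\rho_j^{-2},\quad\|\ma(\cV_j\cap\square)\|_2\le C\rho_j^{a-2},\quad\|\ma(\cF_j\cap\square)\|_p\le C\rho_j^{a/2}.
\]
\end{Lemma}
\begin{proof}
If $\rho_j\le\eta$, then $\cF_j$ is empty and the other bounds follow by counting all edges and sites. Let $\rho_j>\eta$. We may assume that $j$ is large enough for Proposition~\ref{window} to apply, since for the finitely many other $j$ we can use shorter arms.

An edge $\{x,y\}\in\cI_j$ involves an element which is gray for $k=k_j$, and it satisfies the independent event $\cW_{k_j}(x;3\eta,\rho_j/3)$. Consider two sites or two edges, and let $t$ be the minimum of their distance and $\rho_j$. By independence of disjoint annuli, both sites belong to $\cV_j$ with probability at most $C\pi_1(\eta,t)^2\pi_1(t,\rho_j)$. Both edges belong to $\cI_j$, with different gray elements, with probability at most $C(j/b)^2\pi_4(\eta,t)^2\pi_4(t,\rho_j)$. Summing over pairs bounds the second moments by $C\pi_1(\rho_j,1)^{-2}$ and $Cj^2\pi_4(\rho_j,1)^{-2}$, and \eqref{arms} gives the first two claims.

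Proposition~\ref{window}(ii) gives $\E\ma(\cF_j\cap\square)\le Cj\rho_j^a$. Since $\cF_j\subset\cV_{j+1}$, the last claim follows by interpolation.
\end{proof}

Given $K\ge1$, let $j_K(e):=\min\{j\ge K:|\lambda_e|<k_j\}$. We call $e$ \emph{$K$-important} if $e\in\cI_{j_K(e)}$. Let $Z_K(B)$ be the sum of $\min\{c_e,1/c_e\}$ over the $K$-important edges which meet $B$ and have $|\lambda_e|>k_K$. By \eqref{h}, an edge with $|\lambda_e|\ge k_{j-1}$ has $\min\{c_e,1/c_e\}\le C\rho_j^5$. Hence
\begin{equation}\label{Z}
\E Z_K(B)\le C|B|K\rho_K^3 .
\end{equation}

\subsection{A reference function}
The function $x_1$ has a huge energy, because of the edges with very negative label. We replace it by a function which is constant on suitable blocks.

\begin{Lemma}\label{blocks}
There is a measurable partition of $\eta\Z^2$ into \emph{blocks} with the following properties, where $d(x)$ is the diameter of the block of $x$.
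\begin{itemize}
\item[(i)] An edge joining two blocks has label larger than $-1$. If its label is at most $k_j$, it belongs to $\cI_j$ and both blocks are $j$-large.
\item[(ii)] $\max_\square d$ has an exponential tail, uniformly in $\eta$ and $\square$.
\item[(iii)] If $x\notin\cV_j\cup\cF_{\ge j}$, then $d(x)<8\rho_j$.
\end{itemize}
\end{Lemma}
\begin{proof}
We start from the $(-1)$-clusters and proceed in stages $j=1,2,\dots$. At stage $j$ a block is \emph{small} if it is not $j$-large. We first go through the edges with label at most $k_j$ in a fixed order, merging the two current blocks joined by the edge whenever both are small. Then each remaining small block which is joined to another block by such an edge is attached to one such block, which is necessarily $j$-large. Nothing happens once $\rho_j\le\eta$.

After stage $j$ the blocks are $k_j$-connected, and two blocks joined by an edge with label at most $k_j$ are both $j$-large. This gives (i), with $S$ one of these two blocks.

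Two small blocks merge into a block of diameter at most $3\rho_j$. A $j$-large block only absorbs sites within distance $2\rho_j$ during stage $j$, and it is never small later. So each final block lies within distance $1$ of a $(-1)$-cluster or of a set of diameter at most $1$. This gives (ii).

For (iii), take $i\ge j$ with $x\in\cV_{i+1}\setminus\cV_i$. Since $x\notin\cF_i$, the $k_{i+1}$-cluster of $x$ has diameter less than $4\rho_i$. After stage $i+1$ the block of $x$ is contained in this cluster. It is $(i+1)$-large, because it either equals the cluster or is joined to another block by an edge with label at most $k_{i+1}$. Afterwards its diameter grows by at most $\sum_{l\ge i+2}4\rho_l<\rho_i$.
\end{proof}

Let $\varphi(x)$ be the first coordinate of a chosen site in the block of $x$. Set $d_e:=d(x)+d(y)+\eta$ if $e=\{x,y\}$ joins two blocks, and $d_e:=0$ otherwise. Then $|\varphi(x)-x_1|\le d(x)$ and $|\nabla_e\varphi|\le d_e$. Define
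\[
G(\square):=\sum_{e\cap\square\ne\emptyset}c_ed_e^2+m\sum_{x\in\square}d(x)^2 .
\]
Let $\chi_K$ be the indicator of $\{d\ge8\rho_K\}$. Let $G_K(\square)$ be the sum of $c_e(1+d_e)^2$ over the edges meeting $\square$ which join two blocks, with $\chi_K=0$ on at least one of them, plus $m\sum_{x\in\square}(1-\chi_K(x))d(x)^2$.

\begin{Lemma}\label{ref}
For some $p>1$ we have $\|G(\square)\|_p\le C$. Uniformly in $\square$, $\lim_{K\to\infty}\limsup_{\eta\to0}\E G_K(\square)=0$. If $|u-\varphi|\le M$ on $B$, with $M\ge1$, then $U:=\chi_Ku+(1-\chi_K)\varphi$ satisfies
\begin{equation}\label{small}
Q_B(U)\le\cE_B(u)+sm\sum_{x\in B}\chi_K(x)(u(x)-x_1)^2+(M^2+s)\sum_{\square\subset B}G_K(\square).
\end{equation}
\end{Lemma}
\begin{proof}
By Lemma~\ref{blocks}, the edges meeting $\square$ and joining two blocks have total conductance at most $C\sum_j\rho_j^5\#(\cI_j\cap\square)$. Moreover, for every $K\ge1$, the sites of $\square$ outside $\cV_K\cup\cF_{\ge K}$ contribute at most $64\sum_{j\ge K}\rho_j^2\,\ma(\cV_{j+1}\cap\square)$ to $m\sum d(x)^2$. Taking $K=1$, the first claim follows from Lemma~\ref{moments}, Lemma~\ref{blocks}(ii) and H\"older's inequality.

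If $\eta<\rho_K$, the edges counted in $G_K$ have label larger than $k_{K-2}$, by Lemma~\ref{blocks}(i). The sites of $\cV_K\cup\cF_{\ge K}$ contribute at most $64\rho_K^2\,\ma((\cV_K\cup\cF_{\ge K})\cap\square)$ to $G_K$. The second claim follows in the same way.

Finally, on an edge not counted in $G_K$ the gradient of $U$ is that of $u$ or is zero. On the other edges it is at most $M+d_e$. This gives \eqref{small}.
\end{proof}

\subsection{Trees and circuits of bounded resistance}
The \emph{total resistance} of a set of edges is the sum of $1/c_e$ over it. If a connected set of edges in $D$ has total resistance $T$, then by Cauchy--Schwarz any $u$ oscillates on it by at most $(T\cE_D(u))^{1/2}$.

\begin{Lemma}\label{tree}
Let $k\le k_K$, and let $\mathcal C\subset B$ be a $k$-connected union of $(-k_K)$-clusters. Fix a minimal spanning tree of $\mathcal C$ for the labels. Call $x\in\mathcal C$ an \emph{anchor} if $x\in\cR_K$, or if $x$ lies on a path of the tree whose two ends are at distance at least $\rho_K$ from $x$. Then the subtree spanned by the anchors has total resistance at most $\#(\cI_K\cap B)/h(k)+Z_K(B)$.
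\end{Lemma}
\begin{proof}
The edges of the tree have label at most $k$, so it suffices to show that each edge $e$ of the subtree is $K$-important. Let $j=j_K(e)$. Removing $e$ splits the tree into two $k$-connected parts. By minimality, the edges between the two parts have label at least $\lambda_e>-k_j$. So both parts are unions of $(-k_j)$-clusters. Each part contains an anchor. With it, the part contains either its $j$-large $(-k_j)$-cluster or a site at distance at least $\rho_K$ from it. Hence $e\in\cI_j$.
\end{proof}

We call $\square$ \emph{$T$-good} if there is a connected set of edges within distance $1$ of $\square$ which has total resistance at most $T$, whose sites have mass at least $1/T$, and which contains a circuit $\Gamma$ surrounding the closure of $\square$ within distance $1/3$ of it.

\begin{Lemma}\label{good}
For each $\e>0$ there is $T$ such that, for small $\eta$, $\square$ is $T$-good with probability at least $1-\e$.
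\end{Lemma}
\begin{proof}
Fix four thin rectangles along the sides of $\square$, at distance between $1/10$ and $1/5$ from it, each sticking out beyond the two that it crosses. In a square of side $\delta$, consider the mass of the sites with a $0$-path to distance $\delta$. As in Lemma~\ref{moments}, its second moment is comparable to its squared mean, uniformly in $\delta$. We use the Paley--Zygmund inequality in many distant such squares. This gives $\delta,c_1>0$ such that, with probability at least $1-\e/2$, the sites with a $0$-path to distance $\delta$ inside the first rectangle have mass at least $2c_1$.

Now take $K$ large. With probability at least $1-\e/4$ the following events hold.
\begin{itemize}
\item The $(-k_K)$-clusters meeting the rectangles have diameter less than $1/100$.
\item Each rectangle is crossed lengthwise by a $k_K$-path, and in the first one this crossing is $k_K$-connected, within the rectangle, to every $0$-path of diameter at least $\delta$.
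\item The sites of $\cF_{\ge K}$ in the rectangles have mass at most $c_1$.
\end{itemize}
For each rectangle, take the union of the $(-k_K)$-clusters meeting it, and apply Lemma~\ref{tree} to the $k_K$-connected component of this union which contains the crossing. The tree path between the two ends of the crossing consists of anchors, except near its ends. So the union of the four subtrees is connected and contains a circuit $\Gamma$ as required. By \eqref{robust} it has mass at least $c_1$. Its total resistance is bounded in probability, by Lemma~\ref{moments} and \eqref{Z}.
\end{proof}

\section{Proof of Theorem \ref{main} (I): finite volume and zero frequency}\label{s:loc}

\begin{Lemma}\label{glue}
Let $s\ge0$, let $B$ be a box of side $\ell$, and let $1\le M\le\ell$. Let $u$ be a random function on $B$, and let $q$ be the expected fraction of the squares $\square\subset B$ with $\max_\square|u-x_1|>M$. Then there is a function $U$ on $B$ such that $|U-\varphi|\le2M$, $U=\varphi$ at the sites with a neighbour outside $B$, and for all $t\in(0,1)$
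\[
\E Q_B(U)\le(1+t)\,\E Q_B(u)+C(1+s)\,t^{-1}\big(q+M/\ell+1/M\big)^c|B| .
\]
\end{Lemma}
\begin{proof}
Let $L=\sqrt{M\ell}$. Let $\zeta(x)$ be the minimum, over the sites $y$ in the block of $x$, of $1\wedge L^{-1}(\mathrm{dist}(y,B^c)-\eta)_+$. Then $|\nabla_e\zeta|\le d_e/L$. Let $v$ be $u-\varphi$ truncated to $[-2M,2M]$, and set $U:=\varphi+\zeta v$. For $e=\{x,y\}$,
\[
\nabla_eU=(1-\zeta(x))\nabla_e\varphi+\zeta(x)\nabla_e(\varphi+v)+v(y)\nabla_e\zeta .
\]
Here $|\nabla_e(\varphi+v)|\le\max\{|\nabla_eu|,|\nabla_e\varphi|\}$. Moreover $U(x)$ lies between $\varphi(x)$ and $u(x)$.

Call $\square$ irregular if it is within distance $2L+2$ of $B^c$, or if $|u-x_1|$ or $d$ exceeds $M$ somewhere on $\square$ or on an adjacent square. On the other squares and on the neighbours of their sites we have $U=u$. Hence
\[
Q_B(U)\le(1+t)Q_B(u)+\frac{CM^2}{tL^2}\sum_{\square\subset B}G(\square)+C(1+s)\sum_{\square\text{ irregular}}G(\square).
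\]
The expected fraction of irregular squares is at most $C(L/\ell+q+e^{-cM})$. We conclude by H\"older's inequality and Lemma~\ref{ref}.
\end{proof}

We will apply this construction to the translates of $u$ in all boxes of a tiling. The resulting functions equal $\varphi$ along the boundaries, so the edges between different boxes cost at most $C\ell$ per box in mean. By Lemma~\ref{var}, a bound on $\E Q_B(U)/|B|$ valid for all these boxes is therefore a bound on $\Psi(s)-C/\ell$.

\begin{Proposition}\label{loc}
We have $\Psi(s)\le C(1+s)$ and $\|N(B)\|_p\le C(1+s)|B|$ for some $p>1$. Given $s,\e>0$, for every large box $B$ and small $\eta$,
\[
\Psi(s)\le\E N(B)/|B|+\e .
\]
\end{Proposition}
\begin{proof}
The first two bounds follow by testing with $\varphi$. Let $u$ minimize $Q_B$, and let $\square$ be a $T$-good square whose eight adjacent squares lie in $B$. Let $Q'$ be the value of $Q(u)$ on these nine squares. On the good set of edges, $u$ oscillates by at most $(TQ')^{1/2}$, and at one of its sites $(u-x_1)^2\le TQ'/s$. So $|u-x_1|\le3+C_{T,s}\sqrt{Q'}$ on $\Gamma$.

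The Euler--Lagrange equation expresses $u(x)$ as a weighted average of $x_1$ and of the neighbouring values of $u$. By the maximum principle, $|u-x_1|\le6+C_{T,s}\sqrt{Q'}$ on $\square$. Since $\E Q_B(u)\le C(1+s)|B|$, Markov's inequality gives
\[
q\le\Pp(\square\text{ is not $T$-good})+C/\ell+C_{T,s}/M^2 .
\]
We apply Lemma~\ref{glue} and Lemma~\ref{good}, choosing $t$ small and then $T$, $M$, $\ell$ large in this order.
\end{proof}

\begin{Proposition}\label{dc}
We have $\liminf_{\eta\to0}\Psi(0)>0$ and
\[
\lim_{s\downarrow0}\limsup_{\eta\to0}\big(\Psi(s)-\Psi(0)\big)=0 .
\]
\end{Proposition}
\begin{proof}
For fixed $\eta$, replacing $c_e$ by $c_e\vee\delta$ increases $\Psi(0)$ by at most $\eta$ if $\delta$ is small. Let $u$ be the harmonic coordinate of this uniformly elliptic field, that is, $x_1$ plus the corrector. It satisfies the maximum principle, has stationary increments, and $\E[u(x)-u(0)]=x_1$. Moreover $\E\cE_B(u)\le|B|(\Psi(0)+\eta)$.

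\emph{Step 1: oscillations.} Goodness has a finite range of dependence. Fix $T$ large. By a Peierls argument, $\square$ is surrounded by a chain of adjacent $T$-good squares within a random distance $H\ge1$ which has an exponential tail. The circuits of adjacent good squares intersect, because their interiors overlap and neither contains the other. So the circuits of the chain form a connected set of total resistance at most $CH^2$ which surrounds $\square$.

Let $X$ be the oscillation of $u$ on the closure of $\square$. By the maximum principle, $X^2$ is at most $CH^2$ times the energy of $u$ within distance $H+2$ of $\square$. Summing over the values of $H$ and using H\"older's inequality, we get
\[
\|X\|_{3/2}\le C(\Psi(0)+\eta)^{1/2}\le C .
\]
Since $1=\E[u(e_1)-u(0)]\le\E X$, this proves the first claim.

For the second claim, fix $\e_1>0$ and a sequence $\eta\to0$. Since $\Psi$ is increasing, it suffices to find $s>0$ and a subsequence along which $\Psi(s)\le\Psi(0)+\e_1$.

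\emph{Step 2: affine approximation.} The increments of $u$ along the edges of $\Z^2$ are bounded in $L^{3/2}$. Along a subsequence they converge in law to the stationary increments of a function $v$ on $\Z^2$. By the ergodic theorem, $k^{-1}(v(ke_i)-v(0))$ converges in $L^1$ to a limit $\xi_i$. This limit is invariant under both shifts, since the increments along two neighbouring lines differ by two terms only. Hence $\E|v(z)-v(0)-\xi\cdot z|=o(|z|)$, and the average gradient of $v$ over large boxes tends to $\xi$ in $L^1$.

Let $\xi_R$ be the average gradient of $u|_{\Z^2}$ over $[0,R)^2$. Then $\E\xi_R=e_1$ and $\|\xi_R\|_{3/2}\le C$. Fix $\Lambda$ large. We can choose $\ell\ge\Lambda^2$ and then a multiple $R\ge\Lambda^2\ell$ of $\ell$ with the following property. With $B=[0,\ell)^2$, for small $\eta$ in the subsequence,
\begin{equation}\label{affine}
\E|u(y+z)-u(y)-\xi_R\cdot z|\le\ell/\Lambda^2
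\end{equation}
for all $z\in B\cap\Z^2$ and all boxes $y+B$ of the tiling of $[0,R)^2$.

\emph{Step 3: removing the random slope.} For $\xi\in\mathbb R^2$ set
\[
\nu_y(\xi):=\ell^{-2}\min_f\Big\{\cE_{y+B}(f)+\frac\Lambda\ell\sum_{\square\subset y+B}\max_\square|f-\xi\cdot x|\Big\}.
\]
The functions $\nu_y$ are i.i.d., convex and $C\Lambda$-Lipschitz. Testing with $u$ plus a constant, and using \eqref{affine} and Step 1, we get $\E\nu_y(\xi_R)\le\Psi(0)+C/\Lambda$ for small $\eta$.

Choose i.i.d.\ subgradients $p_y$ of $\nu_y$ at $e_1$, so that $\nu_y(\xi_R)\ge\nu_y(e_1)+p_y\cdot(\xi_R-e_1)$. Their average $\bar p$ over the $(R/\ell)^2$ boxes satisfies $\|\bar p-\E\bar p\|_3\le C\Lambda\ell/R$. As $\E\xi_R=e_1$, it follows that $|\E[\bar p\cdot(\xi_R-e_1)]|\le C/\Lambda$. Hence
\[
\E\nu_0(e_1)\le\Psi(0)+C/\Lambda .
\]

\emph{Step 4: conclusion.} Apply Lemma~\ref{glue}, with $s=0$ and $M=\ell/\sqrt\Lambda$, to a minimizer for $\nu_0(e_1)$. The penalty term gives $q\le C/\sqrt\Lambda$. For large $\Lambda$ we obtain $U$ with $|U-\varphi|\le2M$ and $\E\cE_B(U)\le|B|(\Psi(0)+\e_1/3)$. Now apply \eqref{small} to $U$. The last term there has arbitrarily small mean if $K$ is large. By Lemmas~\ref{moments} and \ref{blocks}(iii), the middle term has mean at most $C_KsM^2|B|$, which is small if $s$ is small. The new function still equals $\varphi$ along the boundary of $B$. Tiling gives $\Psi(s)\le\Psi(0)+\e_1$.
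\end{proof}

\section{Proof of Theorem \ref{main} (II): reduction to a network of clusters}\label{s:red}

Fix $s>0$ and a box $B$ of side $\ell$, and let $B^+$ be the concentric box of side $L=\ell+2$. Take $K$ large. The colours black, gray and white now refer to $k=k_K$, and a \emph{black cluster} is a $(-k_K)$-cluster. Let $D$ be the union of the black clusters meeting $B$. Given weights $c'_e\in[0,\infty]$ on the edges of $D$ and a set $\cT\subset D$, define
\[
N(c',\cT):=\min_u\Big\{\sum_{e\subset D}c'_e(\nabla_eu)^2+sm\sum_{x\in\cT}(u(x)-x_1)^2\Big\}.
\]
We always choose minimizers with values between $\min_Dx_1$ and $\max_Dx_1$. We modify $c$ in three ways: $c^+$ is infinite on black edges, $c^-$ vanishes on white edges, and $c^0$ has both modifications. Let $\cT^0$ be the union of the $K$-large black clusters in $D$, and set
\[
N_K:=N(c^0,\cT^0).
\]

\begin{Lemma}\label{max}
Suppose that $c'$ is infinite only on black edges, and let $u$ be a minimizer for $N(c',\cT)$. Let $e$ be an edge with $c'_e>0$ and $\nabla_eu\ne0$, and let $j=j_K(e)$. Assume that
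\begin{itemize}
\item[(i)] $u$ is constant on each $(-k_j)$-cluster;
\item[(ii)] $\nabla u=0$ on all edges with positive weight and label larger than $k_j$;
\item[(iii)] the $(-k_j)$-cluster of each site of $\cT$ is $j$-large.
\end{itemize}
Then $e$ is $K$-important.
\end{Lemma}
\begin{proof}
Let $e=\{x,y\}$ with $u(x)>u(y)$, and let $S=\{z\in D:u(z)>u(y)\}$. By (i), $S$ and $D\setminus S$ are unions of $(-k_j)$-clusters. Let $H$ be the component of $x$ in $S$ for the edges with positive weight and label at most $k_j$. Suppose that $H\cap\cT=\emptyset$, and lower $u$ slightly on $H$. On the edges of this kind which leave $H$, the energy decreases to first order, and $e$ is one of them. By (ii), the other edges contribute only to second order. This contradicts minimality.

So $H$ meets $\cT$. By (iii), $x$ lies in a $j$-large $k_j$-connected subset of $S$. The same argument applies to $y$ in $D\setminus S$.
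\end{proof}

\begin{Proposition}\label{red}
For every $\e>0$,
\[
\lim_{K\to\infty}\liminf_{\eta\to0}\Pp\big(N(B)-\e\le N_K\le N(B^+)+\e\big)=1 .
\]
\end{Proposition}
\begin{proof}
We may assume $D\subset B^+$. Let $\cT=\cR_K\cap D$ and $Z=Z_K(B^+)$. By \eqref{robust} we have $\cT\subset\cT^0\subset\cT\cup\cF_{\ge K+1}$, so
\begin{equation}\label{r0}
0\le N_K-N(c^0,\cT)\le sL^2\ma(\cF_{\ge K+1}\cap B^+).
\end{equation}

\emph{White edges.} Let $c'$ be obtained from $c^+$ by giving weight $0$ to the $K$-important white edges. Let $u$ be a minimizer for $N(c',\cT)$. Suppose that $\nabla u\ne0$ on some white edge of positive weight, and take such an edge with maximal label. By Lemma~\ref{max} it is $K$-important, so its weight is $0$, a contradiction. Hence $u$ also solves the Euler--Lagrange equations for $c^0$, and $N(c',\cT)=N(c^0,\cT)$. Restoring the deleted edges, we get
\begin{equation}\label{r1}
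N(c^+,\cT)\le N(c^0,\cT)+L^2Z .
\end{equation}

\emph{Black edges.} Let $c''$ be obtained from $c^-$ by giving infinite weight to the $K$-important black edges. Let $u$ be a minimizer for $N(c'',\cT)$. Suppose that $\nabla u\ne0$ on some black edge, and take such an edge with minimal label. By Lemma~\ref{max} it is $K$-important, which is again a contradiction. Hence $N(c'',\cT)=N(c^0,\cT)$.

Now let $u$ be a minimizer for $N(c^-,\cT)$. Let $J\subset\mathbb R$ be the union, over the $K$-important black edges $\{x,y\}$, of the intervals with endpoints $u(x),u(y)$. By Cauchy--Schwarz, its length satisfies $|J|^2\le Z\,N(c^-,\cT)$. The map $\psi(t)=t-|J\cap(-\infty,t]|$ is $1$-Lipschitz and is constant on each of these intervals. Testing $N(c'',\cT)$ with $\psi\circ u$, and using $N(c^-,\cT)\le N(B^+)$, we get
\begin{equation}\label{r2}
N(c^0,\cT)^{1/2}\le N(B^+)^{1/2}\big(1+(s\,\ma(\cT)Z)^{1/2}\big).
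\end{equation}

\emph{Conclusion.} We have $\E\ma(\cR_K\cap B^+)\le C|B^+|\rho_K^{-2}$. By \eqref{Z}, both $Z$ and $\ma(\cT)Z$ tend to zero in probability as $K\to\infty$. Since $N(B^+)$ is tight, \eqref{r0} and \eqref{r2} give the upper bound on $N_K$.

For the lower bound, apply \eqref{small} with $\chi_{K-1}$ to a minimizer for $N(c^+,\cT)$, taking $M=L+\max_Bd$. By Lemma~\ref{blocks}(iii) and \eqref{robust}, $\{\chi_{K-1}=1\}\subset\cR_K\cup\cF_{\ge K-1}$. Therefore
\[
N(B)\le N(c^+,\cT)+sL^2\ma(\cF_{\ge K-1}\cap B)+(M^2+s)\sum_{\square\subset B}G_{K-1}(\square).
\]
We conclude by \eqref{r0}, \eqref{r1} and Lemmas~\ref{moments} and \ref{ref}.
\end{proof}

\begin{Corollary}\label{approx}
Given $s,\e>0$, there are a box $B$, a number $\Lambda$ and arbitrarily large $K$ such that
\[
\limsup_{\eta\to0}\Big|\Psi(s)-\frac{\E[N_K\wedge\Lambda]}{|B|}\Big|\le\e .
\]
The parameters $A,B,\Lambda,K$ can be taken the same for two given admissible laws.
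\end{Corollary}
\begin{proof}
By Lemma~\ref{var} and Proposition~\ref{loc}, both $\E N(B)/|B|$ and $\E N(B^+)/|B|$ are close to $\Psi(s)$ if $B$ is large. The variables $N(B)$ and $N(B^+)$ are uniformly integrable, so truncating them at a large level $\Lambda$ has little effect. Now apply Proposition~\ref{red}.
\end{proof}

\section{Proof of Theorem \ref{main} (III): convergence of the network}\label{s:lim}

In this section we consider the triangular model. We fix $s$, $B$ and a large $K$, on which constants may depend, and write $k=k_K$. A site is \emph{open} if its label is at most $0$, and \emph{closed} otherwise.

\begin{Proposition}\label{conv}
As $\eta\to0$, $N_K$ converges in law. Given $A$, the limit does not depend on $F$.
\end{Proposition}

\subsection{Results on scaling limits}
Tile the plane by squares $\Delta$ of side $\rho$, and let $3\Delta$ be the concentric square of side $3\rho$. A site $x\in\Delta$ is \emph{$\rho$-pivotal} if it has four alternating open and closed arms to $\partial(3\Delta)$. Let $\mu^4_\rho$ give weight $b^{-1}$ to each $\rho$-pivotal site. Let $\mu^1_\rho$ give weight $m$ to each $x\in\Delta$ joined to $\partial(3\Delta)$ by an open path.

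\begin{Fact}\label{limits}
As $\eta\to0$ the following holds.
\begin{itemize}
\item[(a)] The pair formed by the black and the open configuration converges in law in the quad-crossing topology \cite[Theorems 1.4 and 1.5]{GPS18}.
\item[(b)] Jointly with the black configuration, the collection of black clusters in a bounded region with diameter above a fixed threshold converges in the Hausdorff sense. The limit is a finite collection and is a measurable function of the limiting configuration \cite[Section 3]{Y24}.
\item[(c)] Jointly with the open configuration, the restrictions of $\mu^4_\rho$ and $\mu^1_\rho$ to each $\Delta$ converge weakly to measurable functions of the limiting configuration \cite[Section 4 and Theorem 5.1]{GPS13}.
\end{itemize}
\end{Fact}
Because the limits in (b) and (c) are functions of those in (a), all these objects converge jointly.

A \emph{configuration of faces} $\Theta$ around the box of radius $t\eta$ is a circuit surrounding the box, made of four monochromatic paths of alternating colours with endpoints on the boundary of the box. Let $\mathcal A_\Theta$ be the event that the centre is joined to each face by an arm of its colour. We use the coupling property of \cite[Section 3]{GPS13} (see also \cite[Section 2.2]{Y18}) in the following form.

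\begin{Fact}\label{faces}
Let $g$ be a function of the states, open or closed, of finitely many sites other than the centre. There is a number $\bar g$ such that $\sup_\Theta|\E[g\,|\,\mathcal A_\Theta]-\bar g|\to0$ as $t\to\infty$.
\end{Fact}

The next lemma follows the second moment method of \cite{GPS13}.

\begin{Lemma}\label{pattern}
Let $g$ be as above, and let $g(x)$ be its translate to $x$. For fixed $\rho$ and every square $J$, the integral $\int_J(g(x)-\bar g)\,\mu^4_\rho(dx)$ tends to $0$ in $L^2$.
\end{Lemma}
\begin{proof}
Let $Y_x=g(x)-\bar g$ if $x$ is $\rho$-pivotal, and $Y_x=0$ otherwise. Two sites $x,y$ are both $\rho$-pivotal with probability at most $P_{x,y}:=C\pi_4(\eta,r)^2\pi_4(r,\rho)$, where $r=(|x-y|\vee\eta)\wedge\rho$. By \eqref{sum}, $b^{-2}\sum_{x,y\in J}P_{x,y}\le C_\rho$. The pairs for which $x$ is within $\sqrt\eta$ of $y$ or of a line of the tiling contribute $o(1)$ to this sum.

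Consider another pair, and fix $t\ll t'$. By Reimer's inequality, the probability that both sites are $\rho$-pivotal and that five disjoint arms cross the annulus of radii $t\eta,t'\eta$ around $x$ is at most $C(t/t')^aP_{x,y}$. If there are only four arms, exploring the interfaces from outside reveals a configuration of faces $\Theta$ and leaves its interior unexplored.

Condition on $\Theta$, on its exterior and on the state of $x$. If $x$ can be $\rho$-pivotal under this conditioning, then it is so exactly on $\mathcal A_\Theta$. On $\mathcal A_\Theta$ the connections between the faces are determined by the state of $x$, so $Y_y$ is determined by the conditioning. Thus
\[
|\E Y_xY_y|\le C\Big((t/t')^a+\sup_\Theta|\E[g\,|\,\mathcal A_\Theta]-\bar g|\Big)P_{x,y}.
\]
Sum over the pairs and let $\eta\to0$, then $t'\to\infty$, then $t\to\infty$.
\end{proof}

\subsection{A finite network}
Fix $\delta\in(0,\rho_K/100)$. A black cluster is \emph{big} if it meets $B$ and has diameter at least $\delta$. A \emph{link} is a gray site of $B$ adjacent to at least two big clusters. Let $N_{K,\delta}$ be defined as $N_K$, keeping only the big clusters, the links and the edges from links to big clusters.

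\begin{Lemma}\label{finite}
$\limsup_{\eta\to0}\Pp(N_K\ne N_{K,\delta})\le C\delta^a$.
\end{Lemma}
\begin{proof}
Let $u$ be a minimizer for $N_K$. Call a gray site \emph{active} if it is an endpoint of a gray edge of $D$ with $\nabla u\ne0$. By Lemma~\ref{max} such an edge is in $\cI_K$, so an active site $x$ satisfies $\cW_k(x;3\eta,\rho_K/3)$. By Proposition~\ref{window} and \eqref{sum}, the expected number of pairs of active sites within distance $2\delta$ is at most
\[
C\eta^{-2}b^{-2}\sum_{0<|z|\le2\delta}\pi_4(\eta,|z|)^2\pi_4(|z|,\rho_K)\le C\delta^a .
\]
Suppose that there is no such pair. Then every gray edge carrying a current joins an active site to a black site. A black cluster of diameter less than $\delta$ is disjoint from $\cT^0$, so any current entering it must also leave it. This would require two active sites within distance $2\delta$. So currents only flow between active sites and big clusters, and by Kirchhoff's law each active site is a link. Removing edges which carry no current does not change the minimum.
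\end{proof}

For a big cluster $\mathcal C$, let $\mu_{\mathcal C}=m\sum_{x\in\mathcal C}\delta_x$. Suppose that a site is adjacent to exactly two big clusters $\mathcal C,\mathcal C'$, and has $i$ and $i'$ neighbours in them. We say that it has \emph{type} $(\mathcal C,\mathcal C',\kappa)$ with $\kappa=ii'/(i+i')$. If it is gray with label $\lambda$, it acts as a conductance $\kappa h(\lambda)$ between $\mathcal C$ and $\mathcal C'$. Let $b\,\nu(\mathcal C,\mathcal C',\kappa)$ be the number of sites of $B$ of this type.

\begin{Lemma}\label{data}
The finite family of big clusters converges in law, jointly with their indicators of being $K$-large, the measures $\mu_{\mathcal C}$ and the numbers $\nu(\mathcal C,\mathcal C',\kappa)$. The expected number of sites adjacent to three big clusters is $o(b)$.
\end{Lemma}
\begin{proof}
The last claim holds because such a site has six alternating arms. By Reimer's inequality and \eqref{arms}, this has probability $o(\pi_4(n))$.

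Fix a sequence $\eta\to0$. By Skorokhod's theorem we may assume that the black clusters and the measures $\mu^1_\rho,\mu^4_\rho$, for all dyadic $\rho$, converge almost surely. By exponential decay we may work in a fixed bounded region. By a first moment bound, the limiting measures do not charge a given line. By the half-plane three-arm estimate, no limiting cluster has diameter exactly $\delta$ or $\rho_K$, or touches $B$ without entering its interior.

If two distinct big clusters are within Hausdorff distance $r$, then at least $c\delta/r$ squares of a grid of mesh $r$ have four arms to distance $\delta/3$. The expected number of such squares is $r^{-3/4+o(1)}$, so this is unlikely for small $r$. Hence, with probability tending to one, the big clusters are in bijection with their limits, and being $K$-large is preserved.

Take $r\ll\rho\ll\delta$. For each limiting cluster choose a union $H_{\mathcal C}$ of squares of a fixed fine grid which contains a neighbourhood of the cluster and lies within distance $r/2$ of it. For small $\eta$, the set $H_{\mathcal C}$ contains the discrete cluster $\mathcal C$ with its neighbours, and lies within distance $r$ of $\mathcal C$. We approximate $\mu_{\mathcal C}$ and $\nu$ by quantities which converge in this coupling.

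\emph{Masses.} Every site of $\mathcal C$ lies in $H_{\mathcal C}$ and is counted by $\mu^1_\rho$. Suppose that $x\in H_{\mathcal C}\setminus\mathcal C$ is counted by $\mu^1_\rho$. Then either $x$ has no black path to distance $\rho/2$, or two disjoint black paths cross the annulus of radii $2r,\rho/2$ around $x$. By Proposition~\ref{window}(ii) and the BK inequality, the sites counted by $\mu^1_\rho$ with one of these properties have expected mass at most $C\rho^a+C_\rho r^a$. So $\mu_{\mathcal C}$ is close in total variation to $\mu^1_\rho|_{H_{\mathcal C}}$.

\emph{Links.} Call $x$ a \emph{candidate} if it is adjacent to two big clusters, or if it is $\rho$-pivotal and within distance $r$ of two big clusters. A candidate satisfies $\cW_k(x;3\eta,\rho)$ and $\cW_k(x;2r,\delta/3)$. Fix a large integer $t$. We call a candidate \emph{exceptional} in each of the following cases.
\begin{itemize}
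\item[(E1)] Three distinct black clusters of the annulus of radii $2r,\rho/4$ around $x$ cross this annulus.
\item[(E2)] There is a gray site $z$ with $0<|z-x|\le3\rho$ such that $\cW_k(z;3\eta,|z-x|/4)$ holds.
\item[(E3)] The ball of radius $t\eta$ around $x$, with $x$ removed, contains a gray site or three open clusters joining neighbours of $x$ to its boundary.
\end{itemize}
We split into disjoint annuli and use Proposition~\ref{window}, together with Reimer's inequality for (E1) and (E3) and with \eqref{sum} for (E2). This bounds the expected number of exceptional candidates by
\[
Cb\big((r/\rho)^a+\rho^a+t^{-a}+o(1)\big).
\]
We claim that a non-exceptional candidate $x$ is adjacent to $\mathcal C$ and $\mathcal C'$ if and only if it is $\rho$-pivotal and lies in $H_{\mathcal C}\cap H_{\mathcal C'}$.

Suppose that $x\in\Delta$ is adjacent to both. Starting from the black configuration, add the open gray sites of $3\Delta\setminus\{x\}$ one at a time. If $\mathcal C$ and $\mathcal C'$ became connected, the site connecting them would satisfy (E2), with $S$ the cluster of $\mathcal C$ just before. So they remain disconnected, and $x$ is $\rho$-pivotal.

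Conversely, suppose that $x\in H_{\mathcal C}\cap H_{\mathcal C'}$ is $\rho$-pivotal. Then two neighbours $y,y'$ of $x$ are joined to $\partial(3\Delta)$ in distinct open clusters of $3\Delta\setminus\{x\}$. Close the gray sites within distance $\rho/2$ of $x$ one at a time. A site which destroys one of the two connections satisfies (E2), with $S$ the remaining cluster of $y$ or $y'$. So $y$ and $y'$ have black paths to distance $\rho/2$. These paths cross the annulus of (E1) in distinct clusters, and so do $\mathcal C$ and $\mathcal C'$. As there are only two crossing clusters, one of $y,y'$ is in $\mathcal C$ and the other in $\mathcal C'$. This proves the claim.

Let $g_\kappa(x)$ be the indicator that the punctured ball in (E3) has exactly two open clusters joining neighbours of $x$ to its boundary, and that the numbers $i,i'$ of neighbours in them satisfy $ii'/(i+i')=\kappa$. A non-exceptional site adjacent to $\mathcal C$ and $\mathcal C'$ has type $(\mathcal C,\mathcal C',\kappa)$ exactly when $g_\kappa(x)=1$. By the claim and Lemma~\ref{pattern},
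\[
\nu(\mathcal C,\mathcal C',\kappa)-\bar g_\kappa\,\mu^4_\rho(H_{\mathcal C}\cap H_{\mathcal C'}\cap B)
\]
tends to zero in probability as $\eta\to0$, $t\to\infty$, $r\to0$ and $\rho\to0$, in this order.

The approximating quantities converge almost surely as $\eta\to0$. Hence $\mu_{\mathcal C}$ and $\nu(\mathcal C,\mathcal C',\kappa)$ are Cauchy in probability. The sequence was arbitrary, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{conv}]
Given the black configuration, the other sites have i.i.d.\ labels, uniform on $(-k,b/2)$. By Lemma~\ref{data}, with probability tending to one no link is adjacent to three big clusters. Moreover, the labels of the links of the various types converge to conditionally independent Poisson processes on $(-k,k]$, with intensities $2\nu(\mathcal C,\mathcal C',\kappa)\,d\lambda$. On the event that every link has a type,
\[
N_{K,\delta}=\min_u\Big\{\sum_{\text{links}}\kappa h(\lambda)(u_{\mathcal C}-u_{\mathcal C'})^2+s\sum_{\mathcal C\ K\text{-large}}\int(u_{\mathcal C}-x_1)^2\,\mu_{\mathcal C}(dx)\Big\}.
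\]
This is a continuous function of the finitely many conductances and measures involved. By \eqref{h}, $N_{K,\delta}$ converges in law. The law of the labels depends only on $n$, so the limit does not depend on $F$. We conclude by Lemma~\ref{finite}, letting $\delta\to0$.
\end{proof}

\section{Proof of Theorem \ref{main} (IV): conclusion}\label{s:end}

\subsection{Convergence}
By Corollary~\ref{approx} and Proposition~\ref{conv}, in the triangular model $\Psi(s)$ converges for each $s>0$ to a limit which does not depend on $F$. By \eqref{spec} and Proposition~\ref{loc}, the holomorphic functions $\Psi$ are locally bounded on $\mathbb C\setminus(-\infty,0]$, uniformly in $\eta$. By Vitali's theorem they converge locally uniformly there. Formula \eqref{spec} also gives, for $w\ge0$,
\begin{equation}\label{compare}
|\Psi(iw)-\Psi(0)|\le\sqrt2\,(\Psi(w)-\Psi(0)),\qquad\frac{\Psi(w)}{\sqrt2}\le|\Psi(iw)|\le\sqrt2\,\Psi(w).
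\end{equation}
By Proposition~\ref{dc}, $\Psi(0)$ converges to a positive limit, and the convergence of $\Psi(iw)$ is uniform near $w=0$. This proves the first part of Theorem~\ref{main}, with $\Sigma(w)=2\lim\Psi(iw)$.

In the square model the same bounds give relative compactness, and positivity of the limits at $0$. For $F,\tilde F$ as in Theorem~\ref{square} the two values of $n$ agree, so we can use the same labels. By \eqref{h}, the ratio of the two conductances tends to one uniformly on the gray edges. The two variables $N_K$ therefore agree up to a factor tending to one. By Corollary~\ref{approx}, the two values of $\Psi(s)$ differ by $o(1)$ for each $s>0$. The argument above extends this to the imaginary axis.

\subsection{High frequencies}
By what we have just proved, we may take $F$ uniform on $[0,1]$. By \eqref{compare}, it suffices to estimate $\Psi(e^{2\tau})$ for large fixed $\tau$. Let $n',b',m'$ be the parameters associated with $\beta/\tau$, and use the labels $b'(U_z-\frac12)$. Then
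\[
\Psi(e^{2\tau})=e^{2\tau}\frac m{m'}\,\Psi'(1),
\]
where $\Psi'$ is defined as $\Psi$, with mesh $1/n'$, mass $m'$ and
\[
h'(\lambda)=\frac{m'}m\exp\Big\{-2\tau-\frac\beta{b'}\lambda\Big\}.
\]
We have $\beta/b'\to\tau$. In both models, \eqref{arms} gives $c\le m'/m\le C\tau^C$. In the triangular model, the ratio limit theorems of \cite{GPS13} state that $\pi_1$ and $\pi_4$ are regularly varying, with indices $-5/48$ and $-5/4$. Hence $n/n'\to\tau^{4/3}$ and $m'/m\to\tau^{91/36}$. It remains to show that $c\le\Psi'(1)\le C$ with constants independent of $\tau$. This proves \eqref{high} and the unboundedness in Theorem~\ref{square}.

For large $\tau$ and $\beta$ we have $h'(\lambda)\le e^{-\lambda}$ for $\lambda\ge-1$, and $h'(\lambda)\ge e^{|\lambda|}$ for $\lambda\le-3$. The energy of $\varphi$ only involves edges with label larger than $-1$. So the proof of Lemma~\ref{ref}, with $\alpha=1$, gives $\Psi'(1)\le C$.

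For the lower bound, fix two unit squares at horizontal distance $1$. Consider the increasing events that a $(-3)$-circuit surrounds both within distance $5$, and that in each square the sites with a $(-3)$-path to distance $10$ have mass at least $c$. By RSW, Paley--Zygmund and FKG, they occur together with probability bounded below. By exponential decay, there are therefore $c_1>0$ and a box $B$ such that, with probability at least $c_1$, some $(-3)$-cluster inside $B$ has mass at least $c_1$ in each of the two squares.

Take $K$ large, and use \eqref{robust}, Lemma~\ref{moments} and Lemma~\ref{tree} with $k=-3$. With probability at least $c_1/2$, there is then a tree in $B$ of total resistance at most $C$ with mass at least $c_1/2$ in each square. If $u$ oscillates by more than $1/2$ on this tree, then $\cE_B(u)\ge c$. Otherwise $|u-x_1|\ge1/4$ on the part of the tree in one of the two squares. In both cases $Q_B(u)\ge c$. Hence $\E N(B)\ge c$, and Lemma~\ref{var} gives $\Psi'(1)\ge c$. This completes the proofs of Theorems~\ref{main} and \ref{square}. \qed

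\appendix
\section{Proof of Proposition \ref{window}}\label{app}

We adapt the stability argument of \cite[Section 8]{GPS18}. Let $x=0$ and write $\cW(r,R)=\cW_k(0;r,R)$. To \emph{tame} a gray element is to replace its label by $-\infty$ or $+\infty$ according to its sign. Taming can destroy the events $\cW_k$ but cannot create them.

Suppose that $\cW(r,R)$ holds, and tame the gray elements with $2r\le|z|\le R/2$ one at a time. If the event survives, the critical configuration has two distinct clusters crossing this smaller annulus, and so it has four alternating arms there. Otherwise let $z$ be the element which destroys the event. We claim that $\cW_k(z;3\eta,|z|/4)$ holds just before $z$ is tamed, and hence also for the original labels. Let $S$ be a witness for $\cW(r,R)$ at that moment, with simple crossings $P\subset S$ and $P'\subset S^c$.

Suppose that $z$ is sent to $+\infty$. Then $z$ lies on one of the crossings, say on $P$. Let $S_1$ be the set of sites joined to the inner boundary by $k$-paths in $S$ which avoid $z$. No black edge leaves $S_1$. Since the event is destroyed, $S_1$ does not reach the outer boundary. So the part of $P$ before $z$ lies in $S_1$ and the part after $z$ lies outside $S_1$. This proves the claim in this case.

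Suppose that $z$ is sent to $-\infty$, and let $H$ be the new black cluster of $z$ in the annulus. If $H$ missed $P'$ or $P$, then $S\cup H$ or $S\setminus H$ would still be a witness. So $H$ meets both. Starting within distance $\eta$ of $z$, there is thus a black path to $P$, which lies in $S$, and a black path to $P'$, which lies in $S^c$. Continuing along $P$ and $P'$ proves the claim.

The label of $z$ and the events $\cW_k(z;3\eta,|z|/4)$, $\cW(r,|z|/2)$ and $\cW(2|z|,R)$ are independent. We argue by induction on $R$ and, for fixed $R$, on decreasing $r$. If the first bound in (i) holds with constant $C_2$ for these three annuli, then quasi-multiplicativity and \eqref{sum} give
\[
\Pp(\cW(r,R))\le C_1\pi_4(r,R)\big(1+C_2^3\,kR^a\big),
\]
with $C_1$ absolute. The induction closes with $C_2=2C_1$ if $c_0$ is small.

For the crossing by one $k$-path, send all gray elements of the smaller annulus to $+\infty$, one at a time. If the crossing survives, that annulus has a critical crossing. Otherwise the first case above applies, with $S$ the whole annulus. The same induction then proves the second bound in (i).

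For (ii), send the gray elements within distance $R+\eta$ of $x$ to $+\infty$, one at a time. On the event in (ii), some $z$ destroys the connection from $x$ to distance $2R$, and the first case applies again. By (i) and \eqref{sum}, the probability is at most
\[
C\pi_1(\eta,R)\,\frac kb\sum_{|z|\le R+\eta}\pi_4(\eta,|z|\vee\eta)\le\frac{CkR^2\pi_1(n)}{\pi_1(R,1)\pi_4(R,1)}\le CkR^a\pi_1(n).
\]
The last step uses \eqref{arms}. \qed

\end{document}
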